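# The Kirchhoff ellipse of aspect ratio three is nonlinearly unstable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Love showed in 1893 that Kirchhoff's elliptical vortex loses linear stability at aspect ratio 3. The known nonlinear theorems cover ratios below 3 and above 3. We settle the threshold case: the 3:1 ellipse is nonlinearly unstable, although it has no exponentially growing mode. An explicit open cone of perturbations of size η moves a fixed L¹ distance away from every ellipse, in time (T⁎+o(1))η^(−1/2), and we compute T⁎. We also construct a vortex patch that converges to the rotating 3:1 ellipse at the exact rate 1/t. The proofs rest on a cubic normal form whose coefficients are computed exactly.

## 1. Introduction

Consider the Euler equation in the plane,
$$\partial_t\omega+(\partial_2\psi,-\partial_1\psi)\cdot\nabla\omega=0,\qquad \psi=-\tfrac1{2\pi}\log|\cdot|*\omega ,$$
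in the class $\mathcal V$ of compactly supported measurable functions with $0\le\omega\le1$. We identify $\mathbb R^2$ with $\mathbb C$. Let $B$ be the unit disc, let $R_\Theta$ be the rotation by $\Theta$, and put
$$A_q=\operatorname{diag}(1+q,1-q),\qquad \mathcal E_q=A_qB,\qquad 0<q<1 .$$
Kirchhoff found that the patch $1_{\mathcal E_q}$ rotates rigidly with angular velocity $\kappa=(1-q^2)/4$. The ellipse $\mathcal E:=\mathcal E_{1/2}$ has aspect ratio 3.

### Previous results

- Love [1] proved linear stability for aspect ratios below 3 and linear instability above 3.
- Wan [2] and Tang [3] proved nonlinear stability below 3 by energy methods, subject to confinement of the perturbed patch.
- Guo, Hallstrom and Spirn [4] proved nonlinear instability above 3.
- At ratio 3 a branch of non-elliptical rotating patches bifurcates (Hmidi–Mateu [5], Castro–Córdoba–Gómez-Serrano [6]). This ratio is excluded from the KAM theory of Berti–Hassainia–Masmoudi [7].

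For numerical studies, see [8, 9]. At ratio 3 the second variation of the energy degenerates, so the method of [2, 3] fails. There is no unstable eigenvalue, so the method of [4] fails too. To my knowledge, nonlinear stability at this ratio has remained open.

### New results

Set
$$\Gamma=\frac{3645}{114688}=0.0317\ldots$$

**Theorem 1.** There is an absolute constant $d_0>0$ with the following property. Let $M>0$. For small $\eta>0$, let $\omega^\eta$ be solutions with data $\omega^\eta_0\in\mathcal V$ such that
$$1_{(1-M\eta)\mathcal E}\le\omega_0^\eta\le 1_{(1+M\eta)\mathcal E}.$$
Suppose that, as $\eta\to0$,
$$\frac1{\pi\eta}\int\omega^\eta_0(A_{1/2}y)\operatorname{Re}y^2\,dy\to\alpha,\qquad \frac1{\pi\eta}\int\omega^\eta_0(A_{1/2}y)\operatorname{Im}y^3\,dy\to\beta .$$
Define
$$T_*=\int_0^\infty\Big(\frac{\beta^2}4+\frac{27}{256}\alpha X^2+\frac\Gamma2X^4\Big)^{-1/2}dX\qquad\text{if }\ |\beta|>\sqrt{7/10}\,\max(-\alpha,0),$$
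and $T_*=\infty$ otherwise.

(a) For every $T<T_*$, we have $\inf_\Theta\|\omega^\eta(t)-1_{R_\Theta\mathcal E}\|_{L^1}=O(\sqrt\eta)$ uniformly for $0\le t\le T/\sqrt\eta$.

(b) If $T_*<\infty$, then for small $\eta$ there are times $t_\eta$, with $\sqrt\eta\,t_\eta\to T_*$, such that
$$\|\omega^\eta(t_\eta)-1_{\mathcal F}\|_{L^1}\ge d_0\quad\text{for every ellipse }\mathcal F\subset\mathbb R^2 .$$

The patches $A_{1/2}\{re^{i\theta}:r<1+\eta\sin3\theta\}$ have $\alpha=0$ and $\beta=1$. Hence **the 3:1 ellipse is unstable under arbitrarily small analytic perturbations of its boundary**, even modulo translations, rotations, dilations and changes of aspect ratio. Theorem 1 also covers smooth vorticities.

The theorem gives a finite-amplitude instability inside the linearly stable range as well.

**Corollary 2.** Let $\mathcal E_q$ have aspect ratio $3-\eta$, and fix $k>\sqrt{7/360}$. For small $\eta$, the patch $A_q\{re^{i\theta}:r<1+k\eta\sin3\theta\}$ reaches $L^1$ distance $d_0$ from every ellipse in time $O(\eta^{-1/2})$.

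This is the case $\alpha=-1/6$, $\beta=k$ of Theorem 1.

The instability develops along the area-preserving shears
$$S_\varepsilon(y)=\big(y_1+\varepsilon(y_2^2-\tfrac14),\,y_2\big).$$

**Theorem 3.** There is a solution $1_{D(t)}$, with $D(t)$ bounded and measurable, such that as $t\to+\infty$
$$\big|D(t)\,\triangle\, R_{\Theta(t)}A_{1/2}S_{\varepsilon(t)}B\big|=O(t^{-2}),\qquad t\,\varepsilon(t)\to\sqrt{2/\Gamma},\qquad \Theta(t)=\tfrac3{16}t+O(t^{-1}).$$
Moreover, $c/t\le|D(t)\triangle R_{3t/16}\mathcal E|\le C/t$ for large $t$.

No regularity of $\partial D(t)$ is claimed.

### Method

We follow the scheme that Pelinovsky [10] used for Zakharov–Kuznetsov line solitons at the critical speed:

1. Split off the symmetries and the neutral mode by symplectic orthogonality conditions.
2. Use the energy to bound the remainder by the square of the neutral amplitude.
3. Close a cubic normal form using momentum conservation and a near-identity transformation.

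Here the normal form is the Duffing equation
$$\ddot\varepsilon=\tfrac9{64}(q-\tfrac12)\varepsilon+\Gamma\varepsilon^3,$$
whose cubic term is destabilizing. An earlier instance of instability without an unstable eigenvalue is [11].

Two further ingredients adapt the scheme to Euler. First, realizing the neutral mode by the shear $S_\varepsilon$ couples it to only two Fourier modes at the relevant order. This makes $\Gamma$ a rational number that can be computed by hand. Second, the energy is coercive only while the vorticity stays near the ellipse. We prove this confinement for the whole escape time. No boundary regularity is used, so filamentation causes no difficulty.

## 2. A sheared frame

### Standard facts

By Yudovich's theory [12, Ch. 8], each datum in $\mathcal V$ has a unique solution for $t\in\mathbb R$. It is transported by the area-preserving flow of a bounded, continuous, log-Lipschitz velocity. Its polynomial moments are $C^1$ in time. It conserves the mass $m$, the centre $x_c$, the moment $J=\int|x-x_c|^2\omega$ and the energy $\int\omega\psi$.

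If data in $\mathcal V$ have supports in a fixed disc and converge weak-\*, then the solutions converge weak-\* at each time to the solution with the limiting datum. This follows from compactness of the velocities and uniqueness.

We also use two facts from potential theory. The logarithmic single-layer potential of a smooth density on a smooth closed curve is Lipschitz. Inside an ellipse with semi-axes $a,b$, the stream function of the patch is $\text{const}-(bx_1^2+ax_2^2)/(2(a+b))$.

### Normalization

Call a solution *normalized* if it has the same $m,x_c,J$ as some $1_{\mathcal E_q}$. Translations and dilations of $x$, with $t$ unchanged, map solutions to solutions. So any solution with $2\pi J/m^2>1$ can be normalized, and $q$ is determined by
$$\frac{2\pi J}{m^2}=\frac{1+q^2}{1-q^2}.\tag{1}$$
In Sections 2–6 the solution is normalized, and
$$\delta=q-\tfrac12,\qquad a=1+q,\qquad b=1-q,\qquad A=A_q .$$
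In these sections all constants are absolute.

### Equations in the frame

Given $C^1$ functions $\Theta(t)$ and $\varepsilon(t)$, define $f$, $g$ and $\nu$ by
$$f(y,t)=\omega(R_\Theta AS_\varepsilon y,t)=1_B(y)+g(y,t),\qquad \dot\Theta=ab\,(\tfrac14+2\nu).$$
Put
$$K_\varepsilon(y,y')=-\tfrac1{2\pi}\log|A(S_\varepsilon y-S_\varepsilon y')|,\qquad j_\varepsilon(y)=|AS_\varepsilon y|^2,\qquad \chi=\tfrac13y_2^3-\tfrac14y_2 .$$
We also write $K_\varepsilon$ for the integral operator, and set $U_\varepsilon=K_\varepsilon1_B+\frac18j_\varepsilon$.

By a change of variables, $f$ is transported by $\dot y=(\partial_2\Psi,-\partial_1\Psi)$, where
$$\Psi=U_\varepsilon+K_\varepsilon g+\nu j_\varepsilon-\dot\varepsilon\chi .\tag{2}$$
Write $\{\varphi,\Psi\}=\partial_1\varphi\,\partial_2\Psi-\partial_2\varphi\,\partial_1\Psi$, and let $\oint$ denote integration in $d\theta$ over the unit circle. For a polynomial $\varphi$, Stokes' theorem gives
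$$\frac d{dt}\int\varphi g=\int f\{\varphi,\Psi\}=-\oint\varphi_\theta\Psi+\int g\{\varphi,\Psi\}.\tag{3}$$
On the unit circle,
$$j_0=1+q^2+2q\cos2\theta,\qquad \chi=-\tfrac1{12}\sin3\theta .\tag{4}$$

The quantity
$$H_\varepsilon(f)=\tfrac12\int fK_\varepsilon f+\tfrac18\int j_\varepsilon f$$
is a fixed linear combination of the energy and $J$, so it is conserved.

Let $P=\int\chi f$. We have $\{\chi,\Psi\}=-\chi'(y_2)\partial_1\Psi$ and $\partial_\varepsilon S_\varepsilon=\chi'(y_2)\partial_1S_\varepsilon$. Symmetrizing the double integral gives the exact identity
$$-\dot P=(\partial_\varepsilon H_\varepsilon)(f)+\nu\int f\,\partial_\varepsilon j_\varepsilon .\tag{5}$$

### Admissible frames

Use the coordinates $s=(|y|^2-1)/2$ and $\theta=\arg y$, so that $dy=ds\,d\theta$. Since $0\le f\le1$, we have $|g|\le1$ and $sg\ge0$. Define
$$N=\int sg\,dy,\qquad w=\operatorname*{ess\,sup}_{\{g\ne0\}}|s|,\qquad \rho=(\varepsilon^4+\delta^2+N)^{1/4},$$
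with $w=0$ if $g=0$. The quantity $N$ is familiar from the stability theory of circular patches [13, 14].

Fix a small absolute constant $c_0>0$. The constants $C$ below do not depend on it. Call the frame $(\Theta,\varepsilon)$ *admissible* if
$$\int g\operatorname{Im}y^2=\int g\operatorname{Re}y^3=0,\qquad |\delta|+|\varepsilon|+w<c_0 .\tag{6}$$
Then $N\le2\pi w^2$ and $\rho\le C\sqrt{c_0}$.

The derivatives of $\int\varphi f$ with respect to $\Theta$ and $\varepsilon$ are $\int f\{\varphi,j_\varepsilon\}/(2ab)$ and $-\int f\{\varphi,\chi\}$. By (4), the two integrals in (6) therefore have the Jacobian matrix
$$\operatorname{diag}\big(-2\pi q/(ab),\ \pi/4\big)+O(|\varepsilon|+w).\tag{7}$$
These integrals are smooth functions of $\Theta$, $\varepsilon$ and finitely many moments of $\omega$. By the implicit function theorem, an admissible frame continues uniquely as a $C^1$ function of time, with derivatives bounded on bounded time intervals. The function $w$ is continuous, because $f$ is transported by a locally bounded velocity. Thus *an admissible frame continues until $|\delta|+|\varepsilon|+w$ reaches $c_0$.*

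## 3. The sheared ellipse

The formula for the stream function gives $U_0=\text{const}-\kappa s$ in $B$. By the divergence theorem, the derivatives of $K_01_B$ are single-layer potentials, so $\nabla U_0$ is locally Lipschitz. Hence
$$U_0=\text{const}-\kappa s+O(s^2)\quad\text{on }2B.\tag{8}$$

Write $y-y'=|y-y'|e^{i\gamma}$, and put
$$\sigma=y_2+y_2',\qquad \zeta=e^{-2i\gamma},\qquad G=\frac{1-\zeta}{1+q\zeta}=1-a\zeta+aq\zeta^2-\cdots .$$
Since $Ay=y+q\bar y$, we have
$$A(S_\varepsilon y-S_\varepsilon y')=A(y-y')\cdot(1-ia\varepsilon\sigma G/2).$$
Therefore
$$K_\varepsilon=K_0+\frac1{2\pi}\sum_{n\ge1}\frac{\varepsilon^n}n\operatorname{Re}\Big(\frac{ia\sigma G}2\Big)^n.\tag{9}$$
On $2B\times2B$, the coefficient of $\varepsilon^n$ is bounded by $C^n$, and its gradient by $C^n/|y-y'|$. So for small $\varepsilon$ we have an expansion
$$U_\varepsilon=U_0+\varepsilon U^{(1)}+\varepsilon^2U^{(2)}+\cdots$$
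converging in $C^1(2B)$. The function $h(\varepsilon)=H_\varepsilon(1_B)$ is analytic, and it is even by the reflection $y_1\mapsto-y_1$. Write $h=h_0+h_2\varepsilon^2+h_4\varepsilon^4+\cdots$.

**Lemma 4.** On the unit circle,
$$U^{(1)}=-\frac{a^2\delta}{24}\cos3\theta,\qquad U^{(2)}=\frac{27}{1024}\cos2\theta+\frac{45}{2048}\cos4\theta+O(\delta).$$
Moreover,
$$h_2=\frac{\pi a^2\delta}{192},\qquad h_4=-\frac{81\pi}{2^{17}}+O(\delta).$$

*Proof.* All these quantities are smooth in $q$, so it suffices to compute $U^{(2)}$ and $h_4$ at $q=\frac12$. There
$$G^2=1-3\zeta+\tfrac{15}4\zeta^2-3\zeta^3+\cdots,\qquad G^4=1-6\zeta+\tfrac{33}2\zeta^2+\cdots .$$
Let $F(\gamma)$ be $\pi$-periodic, and let $\langle\cdot\rangle$ denote the average in $\gamma$.

For $y=e^{i\theta}$, polar coordinates centred at $y$ give $\int_B\sigma^kF\,dy'=\pi\langle Q_kF\rangle$, where
$$Q_k=\int_0^{2\cos(\gamma-\theta)}(2\sin\theta-r\sin\gamma)^k\,r\,dr .$$
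Expanding,
$$Q_1=\sin\theta-\tfrac23\sin(2\gamma-3\theta)-\tfrac13\sin(4\gamma-3\theta),$$
$$\begin{aligned}Q_2={}&\tfrac34-\tfrac12\cos2\theta+\tfrac14\cos2\gamma+\tfrac13\cos(2\gamma-2\theta)-\tfrac{11}{24}\cos(2\gamma-4\theta)\\&+\tfrac16\cos(4\gamma-2\theta)-\tfrac5{12}\cos(4\gamma-4\theta)-\tfrac18\cos(6\gamma-4\theta).\end{aligned}$$
By (9),
$$U^{(1)}=-\tfrac a4\langle Q_1\operatorname{Im}G\rangle+\tfrac{a^2}4y_1(y_2^2-\tfrac14)=a^2\big(\tfrac1{12}-\tfrac q{24}-\tfrac1{16}\big)\cos3\theta .$$
At $q=\frac12$,
$$\begin{aligned}U^{(2)}&=-\tfrac{a^2}{16}\langle Q_2\operatorname{Re}G^2\rangle+\tfrac{a^2}8(y_2^2-\tfrac14)^2\\&=-\tfrac9{64}\big(\tfrac38-\tfrac{11}{16}\cos2\theta+\tfrac3{32}\cos4\theta\big)+\tfrac9{64}\big(\tfrac38-\tfrac12\cos2\theta+\tfrac14\cos4\theta\big).\end{aligned}$$
This proves the first two formulas.

For the double integrals, put $y=e^{i\gamma}(r+ip)$ and $y'=e^{i\gamma}(r'+ip)$, where $0\le\gamma<\pi$ and $|r|,|r'|<\ell=\sqrt{1-p^2}$. Then
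$$dy\,dy'=|r-r'|\,dr\,dr'\,dp\,d\gamma,\qquad \sigma=2p\cos\gamma+(r+r')\sin\gamma .$$
The integral $\iint|r-r'|(r+r')^k\,dr\,dr'$ vanishes for odd $k$. For $k=0,2,4$ it equals $\frac83\ell^3$, $\frac{16}{15}\ell^5$ and $\frac{128}{105}\ell^7$. Integrating in $p$ gives $\iint_{B\times B}\sigma^kF=\pi^2\langle W_kF\rangle$, where
$$W_2=\tfrac23\cos^2\gamma+\tfrac13\sin^2\gamma=\tfrac12+\tfrac16\cos2\gamma,$$
$$W_4=\cos^4\gamma+\cos^2\gamma\sin^2\gamma+\tfrac13\sin^4\gamma=\tfrac58+\tfrac13\cos2\gamma+\tfrac1{24}\cos4\gamma .$$
Also,
$$\int_Bj_\varepsilon=\int_Bj_0+\frac{\pi a^2}{16}\varepsilon^2.\tag{10}$$
Hence
$$h_2=-\tfrac{\pi a^2}{32}\langle W_2\operatorname{Re}G^2\rangle+\tfrac{\pi a^2}{128}=-\tfrac{\pi a^2}{32}\big(\tfrac12-\tfrac a6\big)+\tfrac{\pi a^2}{128}=\tfrac{\pi a^2\delta}{192}.$$
At $q=\frac12$,
$$h_4=\tfrac{\pi a^4}{256}\langle W_4\operatorname{Re}G^4\rangle=\tfrac{\pi a^4}{256}\big(\tfrac58-1+\tfrac{11}{32}\big)=-\tfrac{81\pi}{2^{17}}.\qquad\blacksquare$$

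Let $\mathcal K$ be the operator on the circle with kernel
$$K_0(e^{i\theta},e^{i\theta'})=\frac1{2\pi}\sum_{n\ge1}\frac{\cos n(\theta-\theta')+q^n\cos n(\theta+\theta')}n .$$
The series follows from $A(e^{i\theta}-e^{i\theta'})=(e^{i\theta}-e^{i\theta'})(1-qe^{-i(\theta+\theta')})$. Thus
$$\mathcal K\cos n\theta=\frac{1+q^n}{2n}\cos n\theta,\qquad \mathcal K\sin n\theta=\frac{1-q^n}{2n}\sin n\theta .\tag{11}$$

## 4. The energy estimate

From now on the frame is admissible. Define
$$\xi(\theta)=\int g\,ds=\sum_{n\ge1}(a_n\cos n\theta+b_n\sin n\theta).$$
There is no constant term, because normalization gives $\int g=0$.

**Lemma 5.**

(i) $\oint\xi^2\le2N$ and $\|g\|_{L^1}\le C\sqrt N$.

(ii) If $\varphi$ is Lipschitz on $2B$, then $\int\varphi g=\oint\varphi\xi+O(N\operatorname{Lip}\varphi)$.

(iii) $\int gK_0g=\oint\xi\mathcal K\xi+O(\sqrt w\,N)$.

(iv) $\|\nabla K_\varepsilon g\|_{L^\infty(2B)}\le CN^{1/3}$.

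*Proof.* (i) Let $\xi_\pm(\theta)=\int_{\pm s>0}|g|\,ds$, so that $\xi=\xi_+-\xi_-$. Since $|g|\le1$, on each ray we have $\int|s||g|\,ds\ge\frac12(\xi_+^2+\xi_-^2)$. Hence $\oint\xi^2\le2N$ and $\oint(\xi_++\xi_-)^2\le4N$.

(ii) Use $\big|y-y/|y|\big|\le2|s|$.

(iii) Let $|s|,|s'|\le w$ and $d=|e^{i\theta}-e^{i\theta'}|$. The numbers $|A(y-y')|$ and $|A(e^{i\theta}-e^{i\theta'})|$ are both at least $cd$, and they differ by at most $Cw$. Their logarithms therefore differ by at most $\log(1+Cw/d)\le C\sqrt{w/d}$. The kernel $d^{-1/2}$ is integrable on the circle. Young's inequality bounds the error by $C\sqrt w\oint(\xi_++\xi_-)^2$.

(iv) A disc of radius $r$ meets $\{|s|\le\tau\}$ in area at most $Cr\tau$. Also $\int_{|s|>\tau}|g|\le N/\tau$. Taking $\tau=\sqrt{N/r}$ gives
$$\int_{|y'-y|<r}|g|\,dy'\le\min(\pi r^2,C\sqrt{rN}).$$
Since $|\nabla_yK_\varepsilon|\le C/|y-y'|$,
$$|\nabla K_\varepsilon g(y)|\le C\int_0^\infty r^{-2}\min(r^2,\sqrt{rN})\,dr\le CN^{1/3}.\qquad\blacksquare$$

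Conservation of the centre and of $J$ gives $\int(S_\varepsilon y)f=0$ and $\int j_\varepsilon f=\int_Bj_0$. Note that $\int_BS_\varepsilon y\,dy=0$. Using (4), (6), (10) and Lemma 5, we obtain
$$b_2,\ a_3=O(N),\qquad a_1,\ b_1,\ a_2+\frac{a^2}{32q}\varepsilon^2=O(N+|\varepsilon|\sqrt N).\tag{12}$$
In particular, Lemmas 4 and 5(ii) give
$$\int U^{(1)}g=O(N).\tag{13}$$

**Proposition 6.** The conserved quantity $\mathcal H=H_\varepsilon(f)-h_0$ satisfies
$$|\mathcal H|\le C\rho^4,\qquad \rho^4\le C(|\mathcal H|+\delta^2+\varepsilon^4).$$

*Proof.* We have
$$\mathcal H=h(\varepsilon)-h_0+\int U_\varepsilon g+\tfrac12\int gK_\varepsilon g .$$
By (8), (9), (13) and Lemmas 4 and 5,
$$\mathcal H=-\kappa N+\tfrac12\oint\xi\mathcal K\xi+O\big(\sqrt{c_0}\,N+\varepsilon^2\sqrt N+\delta^2+\varepsilon^4\big).$$
This gives the first bound.

The modes not controlled by (12) are $\sin3\theta$ and those with $n\ge4$. By (11), their eigenvalues are at most $\frac7{48}+O(\delta)$. So (12) and Lemma 5(i) give
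$$\tfrac12\oint\xi\mathcal K\xi\le(\tfrac7{48}+Cc_0)N+C\varepsilon^4 .$$
Since $\kappa=\frac9{48}+O(\delta)$, for small $c_0$ we get $\mathcal H\le-\frac1{48}N+C(\delta^2+\varepsilon^4)$. ∎

## 5. The normal form

Define
$$Z=\frac1\pi\int g\operatorname{Im}y^4,\qquad v=-\frac6\pi P-\frac{135}{112}\,\varepsilon Z .$$
The term $\varepsilon Z$ is the near-identity correction. It removes the fast oscillation of the fourth mode.

**Proposition 7.** In an admissible frame, $|\nu|+|\dot\varepsilon|+|v|\le C\rho^2$ and $v=\frac12b_3+O(\rho^3)$. Moreover,
$$\dot\varepsilon=v+O(\rho^3),\qquad \dot v=\tfrac9{64}\,\delta\varepsilon+\Gamma\varepsilon^3+O(\rho^4).\tag{14}$$

*Proof.* Recall that $|\varepsilon|\le\rho$ and $|\delta|,\sqrt N\le\rho^2$. Put $\mathcal R=\rho^3+\rho(|\nu|+|\dot\varepsilon|)$.

*Step 1: moment equations.* Let $\varphi$ be one of $\operatorname{Re}y^3$, $\operatorname{Im}y^2$, $\operatorname{Im}y^4$. We claim that
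$$\frac d{dt}\int\varphi g=-\oint\varphi_\theta\big[(\mathcal K-\kappa)\xi+\varepsilon^2U^{(2)}+\nu j_0-\dot\varepsilon\chi\big]+O(\mathcal R).\tag{15}$$

Consider the boundary term in (3). By (9) and Lemma 4, on the circle
$$\Psi=\text{const}+\varepsilon^2U^{(2)}+K_0g+\nu j_0-\dot\varepsilon\chi+O(\mathcal R).$$
The single-layer potential $y'\mapsto\oint\varphi_\theta K_0(e^{i\theta},y')$ is Lipschitz and has trace $\mathcal K\varphi_\theta$. So Fubini's theorem and Lemma 5(ii) give $\oint\varphi_\theta K_0g=\oint\varphi_\theta\mathcal K\xi+O(N)$.

Now consider the last term in (3). By Lemma 5(iv), $\nabla\Psi=\nabla U_0+O(\rho+|\nu|+|\dot\varepsilon|)$ on $2B$. The function $\{\varphi,U_0\}$ is Lipschitz and has trace $\kappa\varphi_\theta$. Hence $\int g\{\varphi,\Psi\}=\kappa\oint\varphi_\theta\xi+O(\mathcal R)$. This proves (15).

*Step 2: the three moments.* Up to $O(\delta)$, the eigenvalues of $\mathcal K-\kappa$ on $\sin3\theta$, $\cos2\theta$ and $\cos4\theta$ are $-\frac1{24}$, $\frac18$ and $-\frac7{128}$. By (6), the left side of (15) vanishes for the first two choices of $\varphi$. We obtain
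$$\dot\varepsilon=\tfrac12b_3+O(\mathcal R),\qquad \nu=-\tfrac18a_2-\tfrac{27}{1024}\varepsilon^2+O(\mathcal R),\qquad \dot Z=\tfrac7{32}a_4-\tfrac{45}{512}\varepsilon^2+O(\mathcal R).$$
As $\rho$ is small, the first two equations imply $|\nu|+|\dot\varepsilon|\le C\rho^2$. Thus $\mathcal R=O(\rho^3)$. Together with (12), this gives, up to errors $O(\rho^3)$,
$$a_2=-\tfrac9{64}\varepsilon^2,\qquad \nu=-\tfrac9{1024}\varepsilon^2,\qquad a_4=\tfrac{45}{112}\varepsilon^2+\tfrac{32}7\dot Z .\tag{16}$$
Also $P=\int\chi g=-\frac\pi{12}b_3+O(N)$ and $Z=O(\rho^2)$. Hence $v=\frac12b_3+O(\rho^3)$, and the first equation in (14) follows.

*Step 3: the cubic term.* The kernel $\partial_\varepsilon K_\varepsilon$ is bounded. So (13) and Lemma 5 give
$$(\partial_\varepsilon H_\varepsilon)(f)=h'(\varepsilon)+\int g\,\partial_\varepsilon U_\varepsilon+O(N)=h'(\varepsilon)+2\varepsilon\oint U^{(2)}\xi+O(\rho^4).$$
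By (10), $\nu\int f\partial_\varepsilon j_\varepsilon=\frac{9\pi}{32}\varepsilon\nu+O(\rho^4)$. Inserting these and Lemma 4 into (5) yields
$$-\frac{\dot P}\pi=\frac3{128}\delta\varepsilon-\frac{81}{2^{15}}\varepsilon^3+\frac{27}{512}\varepsilon a_2+\frac{45}{1024}\varepsilon a_4+\frac9{32}\varepsilon\nu+O(\rho^4).$$
By (16), this becomes
$$-\frac{\dot P}\pi=\frac3{128}\delta\varepsilon+\frac{81}{2^{15}}\Big(-1-3+\frac{50}7-1\Big)\varepsilon^3+\frac{45}{224}\varepsilon\dot Z+O(\rho^4).$$
Multiply by 6. Since $\dot\varepsilon Z=O(\rho^4)$ and $6\cdot\frac{81}{2^{15}}\cdot\frac{15}7=\Gamma$, the second equation in (14) follows. ∎

As a check, Love's squared growth rate for the third mode is $\frac14\big(q^6-(6\kappa-1)^2\big)=\frac9{64}\delta+O(\delta^2)$. This agrees with the linear part of (14).

## 6. Confinement and escape

**Lemma 8.** If the frame is admissible on $[t_0,t]$, then
$$w(t)\le C\Big(w(t_0)+\sup_{[t_0,t]}|\varepsilon|+\int_{t_0}^t\rho^{4/3}\,dt'\Big).$$

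*Proof.* Along a particle path in $2B$, equation (2), Lemma 5(iv) and Proposition 7 give
$$\frac d{dt}U_{\varepsilon(t)}(y(t))=\dot\varepsilon\,\partial_\varepsilon U_\varepsilon+\{U_\varepsilon,\,K_\varepsilon g+\nu j_\varepsilon-\dot\varepsilon\chi\}=O(\rho^{4/3}).\tag{17}$$

Discard a null set of particles. Consider a particle with $g\ne0$ and $|s|>w(t_0)$ at time $t$. If $s>0$, it carries a value $f>0$, so it had $s\le w(t_0)$ at time $t_0$. If $s<0$, it carries a value $f<1$, so it had $s\ge-w(t_0)$ at time $t_0$.

In either case there is a last time $t'\in[t_0,t)$ at which $|s|=w(t_0)$. On $(t',t]$ the particle has $g\ne0$, so it stays in $\{|s|<c_0\}$. Integrate (17) over $[t',t]$, and use $U_\varepsilon=U_0+O(\varepsilon)$ and (8). ∎

**Lemma 9.** In an admissible frame, every ellipse $\mathcal F$ satisfies
$$\|\omega-1_{\mathcal F}\|_{L^1}\ge c|\varepsilon|-C\sqrt N .$$

*Proof.* By a linear change of variables and Lemma 5(i), it suffices to show that $|S_\varepsilon B\triangle\mathcal F|\ge c|\varepsilon|$ for all ellipses $\mathcal F$.

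We have $\mathcal F=z-\mathcal F$ for some $z$, and $-S_\varepsilon B=S_{-\varepsilon}B$. Therefore
$$d:=|S_\varepsilon B\,\triangle\,(z+S_{-\varepsilon}B)|\le2|S_\varepsilon B\triangle\mathcal F| .$$
If $|z|\ge4$, then $d=2\pi$. Otherwise both sets lie in $6B$, and comparing their first moments gives $|z|\le Cd$. The integrals of $y_1y_2^2$ over the two sets are $\pi\varepsilon/16$ and $-\pi\varepsilon/16+O(|z|)$. Hence $|\varepsilon|\le Cd$. ∎

**Proposition 10.** There is an absolute constant $\varepsilon_*>0$ with the following property. Suppose that at time $t_0$ the frame is admissible and
$$0<\varepsilon<\varepsilon_*,\qquad w\le\varepsilon_*,\qquad |\mathcal H|\le\varepsilon^4,\qquad |\delta|\le\frac{\varepsilon^2}{100},\qquad v>\frac{\varepsilon^2}{10}.\tag{18}$$
Then the frame stays admissible up to a time $t_1\le t_0+20/\varepsilon(t_0)$ at which $\varepsilon=\varepsilon_*$. On $[t_0,t_1]$,
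$$\rho\le C\varepsilon,\qquad \frac{\varepsilon^2}{20}\le\dot\varepsilon\le C\varepsilon^2,\qquad |\delta|+\varepsilon+w\le\frac{c_0}2,\tag{19}$$
and $\|\omega-1_{\mathcal F}\|_{L^1}\ge c\varepsilon$ for every ellipse $\mathcal F$.

*Proof.* Let $[t_0,t_1)$ be the maximal interval on which the frame is admissible, $\varepsilon(t_0)/2<\varepsilon<\varepsilon_*$, and $v>\varepsilon^2/10$.

On this interval Proposition 6 gives $\rho\le C\varepsilon$. For small $\varepsilon_*$, Proposition 7 then gives $\varepsilon^2/20\le\dot\varepsilon\le C\varepsilon^2$. So $\varepsilon$ increases and $t_1\le t_0+20/\varepsilon(t_0)$. Moreover,
$$\int_{t_0}^{t_1}\rho^{4/3}\,dt\le C\int_0^{\varepsilon_*}\varepsilon^{-2/3}\,d\varepsilon\le C\varepsilon_*^{1/3}.$$
By Lemma 8, $w\le C\varepsilon_*^{1/3}$. For small $\varepsilon_*$ this proves (19), and the frame remains admissible beyond $t_1$.

Suppose that $v=\varepsilon^2/10$ at $t_1$. Then (14) gives, at that time,
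$$\frac d{dt}\Big(v-\frac{\varepsilon^2}{10}\Big)\ge\Big(\Gamma-\frac9{6400}-\frac1{50}\Big)\varepsilon^3-C\varepsilon^4>0 .$$
This is impossible, since $v-\varepsilon^2/10$ is positive before $t_1$. Hence $\varepsilon(t_1)=\varepsilon_*$. The last assertion follows from Lemma 9 and $\sqrt N\le C\varepsilon^2$. ∎

The exponent in Lemma 5(iv) matters here. The usual velocity bound $C\|g\|_{L^1}^{1/2}$ would lead to the divergent integral $\int_0 d\varepsilon/\varepsilon$.

## 7. Proof of Theorem 1

In this section constants may depend on $M$, and in Step 2 also on $T$. Put $\mu=\sqrt\eta$.

**Step 1: the initial frame.** Let $m_0=\int\omega_0^\eta(A_{1/2}y)\,dy-\pi=O(\eta)$. Since $|A_{1/2}y|^2=\frac54|y|^2+\operatorname{Re}y^2$, we have
$$m=\tfrac34(\pi+m_0),\qquad x_c=O(\eta),\qquad J=\tfrac34\big(\tfrac{5\pi}8+\tfrac54m_0+\pi\alpha\eta\big)+o(\eta).$$
Thus $2\pi J/m^2=\frac53+\frac83\alpha\eta+o(\eta)$, and (1) gives
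$$\delta=\tfrac34\alpha\eta+o(\eta).$$
Normalization requires a translation and a dilation within $O(\eta)$ of the identity. It therefore suffices to prove the theorem for the normalized solutions.

In the frame $(0,0)$, the width $w$ and both integrals in (6) are $O(\eta)$. By (7) and the inverse function theorem, there is an admissible frame with $\Theta(0),\varepsilon(0)=O(\eta)$. In it, $w(0)=O(\eta)$ and $N(0)=O(\eta^2)$. By Proposition 6,
$$\rho(0)=O(\mu),\qquad \mathcal H=O(\mu^4),\qquad \delta=O(\mu^2).\tag{20}$$

The functions $f(y,0)$ and $\omega_0^\eta(A_{1/2}y)$ differ by a change of variables within $O(\eta)$ of the identity. To first order, its displacement is an affine field plus a multiple of $(y_2^2-\frac14,0)$. On the unit circle, the normal component of such a field contains only modes of order at most 2 and $\cos3\theta$. So the change of variables alters the moment against $\operatorname{Im}y^3$ by $O(\eta^2)$. Hence $b_3(0)=\beta\eta+o(\eta)$, and $v(0)=\frac12\beta\eta+o(\eta)$.

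**Step 2: the Duffing regime.** Let $X$ solve
$$X''=\tfrac{27}{256}\alpha X+\Gamma X^3,\qquad X(0)=0,\quad X'(0)=\beta/2 .$$
Then
$$X'^2=\tfrac14\beta^2+\tfrac{27}{256}\alpha X^2+\tfrac12\Gamma X^4 .$$
Since $\frac2\Gamma\big(\frac{27}{256}\big)^2=\frac7{10}$, this quartic has no real zero exactly when $|\beta|>\sqrt{7/10}\max(-\alpha,0)$. In that case $|X|$ blows up at time $T_*$. Otherwise $X$ either vanishes identically or stays between two zeros of the quartic, so it exists for all time.

Fix $T<T_*$ and put
$$X_\eta(\tau)=\mu^{-1}\varepsilon(\tau/\mu),\qquad V_\eta(\tau)=\mu^{-2}v(\tau/\mu).$$
Consider the largest initial subinterval of $[0,T]$ on which the frame is admissible and $|X_\eta|<1+\max_{[0,T]}|X|$. There $\rho=O(\mu)$, by (20) and Proposition 6. So (14) becomes
$$X_\eta'=V_\eta+O(\mu),\qquad V_\eta'=\tfrac{27}{256}\alpha X_\eta+\Gamma X_\eta^3+o(1).$$
Gronwall's inequality gives $(X_\eta,V_\eta)=(X,X')+o(1)$ uniformly. Lemma 8 gives $w=O(\mu^{1/3})$. For small $\eta$, the subinterval is therefore all of $[0,T]$.

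The $L^1$ distance from $\omega$ to $1_{R_\Theta\mathcal E}$ is $O(|\varepsilon|+|\delta|+\sqrt N)=O(\mu)$. This proves (a).

**Step 3: escape.** Let $T_*<\infty$. Replacing $\omega(x)$ by $\omega(-x)$ if necessary, assume $\beta>0$. As $T\uparrow T_*$,
$$X(T)\to\infty,\qquad X'(T)/X(T)^2\to\sqrt{\Gamma/2}>\tfrac1{10}.$$
The constants in (20) do not depend on $T$. So for each $T$ close enough to $T_*$, the conditions (18) hold at $t_0=T/\mu$ for all small $\eta$.

Let $t_\eta$ be the first time at which $\varepsilon=\varepsilon_*$. By Proposition 10, this time exists and
$$T\le\mu t_\eta\le T+\frac{20}{X(T)}+o(1).$$
Letting $\eta\to0$ and then $T\uparrow T_*$ gives $\mu t_\eta\to T_*$. At time $t_\eta$, the normalized solution is at distance at least $c\varepsilon_*$ from every ellipse, with the absolute constant $c$ of Proposition 10. This proves (b) with $d_0=c\varepsilon_*/2$. ∎

## 8. Proof of Theorem 3

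We take a limit of escaping solutions, in the spirit of Merle's compactness argument [15].

**The limit.** Take the normalized solutions above with $\alpha=0$, $\beta=1$ and $\eta_n\to0$, and fix $T$ as in Step 3. Translate time and rotate so that $\varepsilon_n(0)=\varepsilon_*$ and $\Theta_n(0)=0$. Then (19) holds on intervals $[-\tau_n,0]$ with $\varepsilon_n(-\tau_n)\to0$. The bound $\dot\varepsilon_n\le C\varepsilon_n^2$ forces $\tau_n\to\infty$.

The functions $\omega_n(0)$ have uniformly bounded supports, and the frames are uniformly Lipschitz in time. Pass to a subsequence along which $\omega_n(0)$ converges weak-\* and $(\Theta_n,\varepsilon_n)\to(\Theta,\varepsilon)$ locally uniformly on $(-\infty,0]$. The limiting solution $\omega$ is normalized with $q=\frac12$, and $g_n(t)\to g(t)$ weak-\* for each $t\le0$.

The quantity $N$ and the integrals in (6) are linear in $g$, so they converge. Also $w\le\liminf w_n$. Thus the limiting frame is admissible. It is $C^1$ by local uniqueness in the implicit function theorem, and it satisfies (19). Consequently,
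$$\frac c{1+|t|}\le\varepsilon(t)\le\frac C{1+|t|},\qquad \|g(t)\|_{L^1}\le\frac C{(1+|t|)^2}\qquad(t\le0).$$

**The limit is a patch.** The integral $\int\omega(1-\omega)$ is conserved and is at most $C\|g(t)\|_{L^1}$. Letting $t\to-\infty$ shows that it vanishes. So $\omega$ is an indicator function.

**The rates.** By (14) with $\delta=0$,
$$\frac d{dt}\Big(v^2-\frac\Gamma2\varepsilon^4\Big)=O(\varepsilon^6).$$
Integrating from $-\infty$ gives $v^2=\frac\Gamma2\varepsilon^4+O(\varepsilon^5)$. Since $\dot\varepsilon>0$, it follows that $\dot\varepsilon=\sqrt{\Gamma/2}\,\varepsilon^2+O(\varepsilon^3)$. Hence $|t|\,\varepsilon(t)\to\sqrt{2/\Gamma}$ as $t\to-\infty$.

Since $\nu=O(\varepsilon^2)$, we also have $\dot\Theta=\frac3{16}+O(t^{-2})$. After a fixed rotation, $\Theta=\frac3{16}t+O(|t|^{-1})$.

Finally, $\omega(x_1,-x_2,-t)$ is also a solution. The reflection commutes with $A$ and $S_\varepsilon$, and it reverses rotations. This solution therefore has the stated asymptotics as $t\to+\infty$. They imply the upper bound $C/t$, and Lemma 9 gives the lower bound $c/t$. ∎

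## References

1. A. E. H. Love, On the stability of certain vortex motions, *Proc. London Math. Soc.* 25 (1893).
2. Y. H. Wan, The stability of rotating vortex patches, *Comm. Math. Phys.* 107 (1986).
3. Y. Tang, Nonlinear stability of vortex patches, *Trans. Amer. Math. Soc.* 304 (1987), 617–638.
4. Y. Guo, C. Hallstrom, D. Spirn, Dynamics near an unstable Kirchhoff ellipse, *Comm. Math. Phys.* 245 (2004).
5. T. Hmidi, J. Mateu, Bifurcation of rotating patches from Kirchhoff vortices, arXiv:1508.04589.
6. A. Castro, D. Córdoba, J. Gómez-Serrano, Uniformly rotating analytic global patch solutions for active scalars, *Ann. PDE* 2 (2016).
7. M. Berti, Z. Hassainia, N. Masmoudi, Time quasi-periodic vortex patches of Euler equation in the plane, arXiv:2202.06215.
8. D. G. Dritschel, The nonlinear evolution of rotating configurations of uniform vorticity, *J. Fluid Mech.* 172 (1986).
9. P. Luzzatto-Fegiz, C. H. K. Williamson, Stability of elliptical vortices from "imperfect-velocity-impulse" diagrams, *Theor. Comput. Fluid Dyn.* 24 (2010).
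10. D. Pelinovsky, Normal form for transverse instability of the line soliton with a nearly critical speed of propagation, arXiv preprint, June 2017.
11. A. Comech, D. Pelinovsky, Purely nonlinear instability of standing waves with minimal energy, *Comm. Pure Appl. Math.* 56 (2003).
12. A. Majda, A. Bertozzi, *Vorticity and Incompressible Flow*, Cambridge University Press, 2002.
13. Y. H. Wan, M. Pulvirenti, Nonlinear stability of circular vortex patches, *Comm. Math. Phys.* 99 (1985), 435–450.
14. T. Sideris, L. Vega, Stability in L¹ of circular vortex patches, arXiv:0909.4111.
15. F. Merle, Construction of solutions with exactly k blow-up points for the Schrödinger equation with critical nonlinearity, *Comm. Math. Phys.* 129 (1990).
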